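\documentclass[11pt,a4paper,oneside]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\va}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Two Short Proofs: Stable Ergodicity on Tori\\ and Delocalization on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
Ulliana's thesis \cite{U} has two main theorems, and we give a simpler proof of each.

The first, due to Argentieri and Ulliana, says that an ergodic toral automorphism with two-dimensional center is stably ergodic in the $C^{22}$ topology. Our proof uses neither KAM theory nor the manifold structure of accessibility classes. It also gives more: the perturbation need only be of class $C^2$ and small in $C^1$.

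The second, due to Avila and Ulliana, says that on a large graph with regular integrated density of states, a small change of the potential removes the large atoms of most spectral measures. We prove it by showing that one bounded quantity can be lowered by a fixed amount as long as the conclusion fails.

\chapter*{Introduction}
The two theorems are independent, and so are the two chapters below.

\paragraph*{Dynamical Systems}
Chapter \ref{ch:torus} rests on two observations. Two almost closed unstable leaves must cross when they are seen from the center plane, and this makes accessibility classes dense at a polynomial rate. That rate beats the growth of the holonomies, so that plain averaging linearizes them when the map is not accessible.

\paragraph*{Quantum Dynamics}
Chapter \ref{ch:graphs} measures localization by the probability that two independent samples of the spectral measure at a random vertex nearly coincide. This probability is lowered by maximizing a signed sum over the eigenvalues, which sees only a sparse random set of energies.

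\paragraph*{Outline}
Each chapter states its theorem, discusses earlier work, describes the plan and then gives the proof. From dynamics we quote only the standard description of the invariant foliations and the Burns--Wilkinson criterion (Theorems \ref{foliations} and \ref{BW}). The other outside tools are textbook results. No lemma of \cite{U} or \cite{AU} is used.

\chapter{Stable Ergodicity of Toral Automorphisms}\label{ch:torus}

\section{Introduction}

A matrix $A\in SL(N,\Z)$ acts on $\T^N=\R^N/\Z^N$ preserving volume, and it is ergodic exactly when no eigenvalue is a root of unity. Write $\R^N=E^s\oplus E^c\oplus E^u$ for the splitting given by the eigenvalues inside, on and outside the unit circle. Hirsch, Pugh and Shub \cite{HPS} raised the following problem.

\begin{question}
If $A$ is ergodic, is every nearby volume preserving diffeomorphism ergodic?
\end{question}

For $E^c=0$ this is Anosov's theorem. Rodriguez Hertz \cite{RH} treated $\dim E^c=2$ when all positive powers of $A$ are irreducible, for $C^5$-small perturbations if $N\ge6$ and $C^{22}$-small ones if $N=4$. Argentieri and Ulliana \cite{AU}, \cite[Chapter 2]{U} removed the irreducibility, in the $C^{22}$ topology; see \cite{P} for an application. They prove a minimality criterion by showing that certain saturated sets are simply connected. They then invoke the theorem that accessibility classes are manifolds \cite{RV}, and finish with the KAM argument of \cite{RH}. We avoid these three steps and prove a statement that contains theirs.

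\begin{theorem}\label{main1}
Let $A\in SL(N,\Z)$ be ergodic, with $\dim E^c=2$. Every volume preserving $C^2$ diffeomorphism of $\T^N$ that is sufficiently $C^1$-close to $A$ is ergodic. In particular, $A$ is stably ergodic in $C^{22}_{\mathrm{vol}}$.
\end{theorem}

Several ingredients come from earlier work. The framework is that of \cite{RH}: the logarithmic drift and slow growth of holonomies, recurrence by pigeonhole, the maps $T_n$, and the alternative at the fixed point. Regularity of holonomies between center leaves goes back to \cite{PSW}. Lattice translations and a winding argument are used in \cite{AU} to force intersections with accessibility classes. The averages in Section \ref{averaging} are Herman's \cite{H}; see \cite{WX} for abelian actions. Playing slow growth of derivatives against a rate of convergence is familiar from rigidity theory \cite{FKS,GKS}. What we add is the crossing argument, which makes minimality quantitative, and the use of the resulting rate in place of KAM theory.

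\section{Background and Organization}

\subsection{Partial Hyperbolicity}

A diffeomorphism $f$ that is $C^1$-close to $A$ is partially hyperbolic and center bunched, with a continuous splitting $E^s_f\oplus E^c_f\oplus E^u_f$. An \emph{$su$-path} is a path made of finitely many \emph{legs}, each lying in a stable or an unstable leaf. The \emph{accessibility class} $AC(x)$ consists of the endpoints of the $su$-paths starting at $x$. The map is \emph{accessible} if there is only one class, and \emph{essentially accessible} if each measurable union of classes has zero or full volume.

\begin{theorem}[Burns--Wilkinson \cite{BW}]\label{BW}
A volume preserving $C^2$ diffeomorphism of a closed manifold is ergodic if it is partially hyperbolic, center bunched and essentially accessible.
\end{theorem}

\subsection{Lifts and Perturbations}

The center eigenvalues of $A$ are not real. Choose a Euclidean norm for which $E^s,E^c,E^u$ are orthogonal, $A|_{E^c}$ is a rotation, and $\|A|_{E^s}\|,\|A^{-1}|_{E^u}\|<\lambda$ for some $\lambda\in(\frac12,1)$. We write $x=x^s+x^c+x^u$ and fix
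\[
a=\frac1{4N^2},\qquad \beta=\frac1{100N^2},\qquad \mu=\lambda^{-\beta/12}\in(1,2).
\]
Since $A-I$ is invertible, $f$ has a fixed point near $0$. After conjugating by a translation, it has a lift $F=A+G$ with $F(0)=0$, where $G$ is $\Z^N$-periodic and $C^1$-small. From now on leaves and accessibility classes are taken in $\R^N$.

\begin{theorem}[{\cite[\S\S6--7]{HPS}, \cite[\S2]{RH}}]\label{foliations}
Let $\kappa>0$, and let $f$ be $C^2$ and sufficiently $C^1$-close to $A$. For $*=s,u,c,cs,cu$ there is a continuous foliation $W^*$ tangent to $E_f^*$, invariant under $F$ and $\Z^N$, whose leaves are $\kappa$-Lipschitz graphs over the whole of $E^*$. The foliation $W^s$ refines $W^{cs}$, the foliation $W^u$ refines $W^{cu}$, and $W^c(x)=W^{cs}(x)\cap W^{cu}(x)$. The leaves $W^c(x)$ are uniformly $C^2$ and lie at uniformly bounded distance from $x+E^c$.
\end{theorem}

The center leaves are $C^2$ because $f$ is $2$-normally hyperbolic, which is a $C^1$-open condition. We identify each center leaf with $E^c$ through the coordinate $w\mapsto w^c$. The restriction $F^j:W^c(x)\to W^c(F^jx)$ then becomes a diffeomorphism $F^j_x$ of $E^c$. We take $\kappa$ and the $C^1$ neighborhood of $A$ so small that:
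\begin{itemize}
\item $F$ contracts the distance between two points of a stable leaf by the factor $\lambda$, and $F^{-1}$ does the same on unstable leaves;
\item all the maps $F_x^{\pm1}$ are $\mu$-Lipschitz;
\item $B=DF^1_0(0)$ has no real eigenvalue.
\end{itemize}
The neighborhood will not be shrunk again. The letter $C$ denotes constants that may depend on $f$, in particular on its $C^2$ norm. For instance $\|D^2F_x^{\pm1}\|\le C$.

\subsection{Plan of Proof and Structure of the Chapter}

Section \ref{geometric} shows that holonomies over distance $L$ have $C^{3/2}$ size $O(L^\beta)$. Section \ref{algebraic} provides lattice vectors whose center component is not too small. Section \ref{minimality} shows that the classes of the lattice points within distance $L$ of a point $x$ come within $L^{-a}$ of $x$. In Section \ref{ergodicity} we look at the class of $0$. If it meets $W^c(0)$ in a second point, then $f$ is accessible. If not, we average the holonomies, and the averages converge in $C^1$ because $\beta$ is much smaller than $a$.

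\section{Geometric Preliminaries}\label{geometric}

\subsection{Two Elementary Facts}

Let $[\,\cdot\,]_\alpha$ denote the H\"older seminorm, $0<\alpha\le1$. If $u$ is $C^1$ on the closed disc $D$ of center $z$ and radius $t$, Taylor's formula gives
\begin{equation}\label{interp}
\|Du(z)\|\le 2t^{-1}\sup_D|u|+t^\alpha[Du]_\alpha .
\end{equation}
For maps of the plane we put $\|u\|_*=\|Du\|_\infty+[Du]_{1/2}$.

\begin{lemma}\label{brouwer}
Let $\ell$ be a linear isomorphism between two Euclidean planes, and let $\Psi$ be continuous on the disc $|p|\le K$, with $|\Psi-\ell|\le K/\|\ell^{-1}\|$. Then $\Psi$ has a zero.
\end{lemma}

\begin{proof}
Apply Brouwer's theorem to $p\mapsto\ell^{-1}(\ell p-\Psi(p))$.
\end{proof}

\subsection{Invariant Manifolds and Holonomies}

Let $x,y\in\R^N$. Since the leaves are graphs with small Lipschitz constant, $W^u(x)$ meets $W^{cs}(y)$ in a single point $x'$, and $W^s(x')$ meets $W^{cu}(y)$ in a single point $[x,y]$. Both points depend continuously on $(x,y)$ and lie within $C|x-y|$ of $y$. Moreover
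\[
[x,y]\in AC(x)\cap W^c(y).
\]
Let $h_{xy}:W^c(x)\to W^c(y)$ be the map $w\mapsto[w,y]$, which we also read as a map of $E^c$. If $y$ lies in $W^s(x)$ or $W^u(x)$, it is the stable or unstable holonomy; it sends $x$ to $y$, and its inverse is $h_{yx}$. In general $h_{xy}$ is the composition of the holonomies along the two legs from $x$ to $[x,y]$. So it is always a bijection that keeps each point in its accessibility class.

\begin{lemma}\label{holonomy}
The map $h_{xy}$ is a $C^1$ diffeomorphism, and $Dh_{xy}(z)$ is continuous in $(x,y,z)$. If $L\ge2$ and $|x-y|\le L$, then
\[
\sup_{z\in E^c}|h_{xy}(z)-z|\le C\log L,\qquad \|h_{xy}\|_*\le CL^\beta .
\]
\end{lemma}

\begin{proof}
Suppose first that $y\in W^s(x)$. Let $w\in W^c(x)$ and $w'=[w,y]\in W^s(w)$. Center leaves stay at bounded distance from the linear ones, so $|w-w'|\le2|(w-w')^s|\le CL$. Hence $|F^jw-F^jw'|\le CL\lambda^j$. As $A$ is an isometry on $E^c$, telescoping gives
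\[
|(w-w')^c|\le\sum_{j\ge0}|G(F^jw)-G(F^jw')|\le C\sum_{j\ge0}\min(1,L\lambda^j)\le C\log L .
\]
Now set $\phi_j=(F^j_y)^{-1}\circ F^j_x$. The map $(F_y^j)^{-1}$ is $\mu^j$-Lipschitz, and $\phi_j$ is a composition of $2j$ maps that are $\mu$-Lipschitz and have bounded second derivatives. Therefore
\[
\|h_{xy}-\phi_j\|_\infty\le CL\lambda^j\mu^j,\qquad \|D\phi_j\|_\infty+\Lip(D\phi_j)\le C\mu^{4j}.
\]
Let $j_0$ be the least integer with $L\lambda^{j_0}\le1$. For $j\ge j_0$ apply \eqref{interp} to $u=\phi_{j+1}-\phi_j$, with $\alpha=1$ and $t=\lambda^{(j-j_0)/2}$. This gives $\|Du\|_\infty\le C\mu^{4j}t$. Since $[Du]_{1/2}^2\le2\|Du\|_\infty\Lip(Du)$, we obtain
\[
\|\phi_{j+1}-\phi_j\|_*\le C\mu^{4j}\lambda^{(j-j_0)/4}.
\]
These bounds are summable because $\mu^4\lambda^{1/4}<1$. So $h_{xy}$ is $C^1$, and $\|h_{xy}\|_*\le C\mu^{4j_0}\le CL^{\beta/3}$.

Unstable holonomies are treated in the same way with $F^{-1}$, and the chain rule gives the estimates for a composition of two holonomies. Finally, $h_{xy}(z)$ is jointly continuous, so \eqref{interp} with $\alpha=\frac12$ shows that its derivative is too.
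\end{proof}

\subsection{Paths with Jumps}

\begin{lemma}\label{jumps}
Let $L\ge2$ and $0<\va\le1$. Suppose that any two consecutive points of $x_0,\dots,x_6$ are either within distance $\va$, or within distance $L$ and on a common stable or unstable leaf. Then $AC(x_0)$ meets $W^c(x_6)$ within $CL^{6\beta}\va$ of $x_6$.
\end{lemma}

\begin{proof}
Put $y_0=x_0$ and $y_{i+1}=[y_i,x_{i+1}]$, so that $y_i\in AC(x_0)\cap W^c(x_i)$. The point $[x_i,x_{i+1}]$ is within $C\va$ of $x_{i+1}$ in the first case, and equal to it in the second. By Lemma \ref{holonomy}, $|y_{i+1}-x_{i+1}|\le CL^\beta|y_i-x_i|+C\va$.
\end{proof}

\section{Algebraic Preliminaries}\label{algebraic}

\begin{lemma}\label{arithmetic}
There is $e\in E^u$ with the following property. If $n\in\Z^N$ and $|n^u-je|<1$ for some integer $j\neq0$, then $|n^c|\ge C^{-1}|n|^{-N}$.
\end{lemma}

\begin{proof}
Let $Y\subset E^s\oplus E^u$ be the real span of $\{n\in\Z^N:n^c=0\}$. It is rational and $A$-invariant. If it contained $E^u$, then $A$ would induce on $\R^N/Y$ an integer matrix of spectral radius $1$ that retains the center eigenvalues. By Kronecker's theorem these would be roots of unity. So we can choose $e\in E^u$ at distance $1$ from $Y$. If $n^c=0$, then $n\in Y$, and $n^u\in Y$ by invariance. Thus the hypothesis forces $n^c\ne0$.

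The rest is Liouville's argument. Let $\zeta$ be a center eigenvalue, and let $\xi\neq0$ be a row vector with entries in $\Z[\zeta]$ and $\xi A=\zeta\xi$. It vanishes on $E^s\oplus E^u$, and it is injective on $E^c$, which contains no invariant line. So $\xi n=\xi n^c$ is a nonzero algebraic integer of degree at most $N$. Its conjugates are $O(|n|)$ and their product is a nonzero integer. The bound follows.
\end{proof}

\section{Proof of the Minimality Criterion}\label{minimality}

\begin{theorem}\label{density}
For all large $L$ and every $x\in\R^N$ there is $k\in\Z^N$, with $|k-x|\le L$, such that $AC(k)$ meets $W^c(x)$ within $L^{-a}$ of $x$, and $AC(x)$ meets $W^c(k)$ within $L^{-a}$ of $k$.
\end{theorem}

In particular, a nonempty closed union of classes in $\T^N$ contains $0$, hence the class of $0$, hence every point. This recovers the criterion of \cite{AU}.

\begin{proof}
After an integer translation, $|x|\le C$. Define $\va$ by $L=\va^{-3N^2}$.

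\emph{Closing up an unstable leaf.} For integers $0\le j\le C\va^{-N}$, let $x_j$ be the point of $W^u(x)$ with $(x_j-x)^u=je$. By pigeonhole there are $i<j$ and $n\in\Z^N$ with $|x_j-x_i-n|\le\va$. By Lemma \ref{arithmetic},
\begin{equation}\label{period}
|n|\le C\va^{-N},\qquad |n^c|\ge C^{-1}\va^{N^2}.
\end{equation}
On $[0,1]$, let $\gamma$ run from $x_i$ to $x_j$ in $W^u(x)$, above the segment joining their $E^u$ coordinates, and then straight to $x_i+n$. Extend it to $\R$ by $\gamma(t+1)=\gamma(t)+n$. For all $t$,
\begin{equation}\label{curve}
|\gamma(t)-tn|\le C\va^{-N},\qquad \operatorname{dist}\big(\gamma(t),W^u(x+\lfloor t\rfloor n)\big)\le C\va .
\end{equation}

\emph{Crossing two such curves.} Repeat the construction with $0$ in place of $x$, obtaining a pair $(\gamma',m)$. As $0$ is fixed, the pair $(F\circ\gamma',Am)$ also satisfies \eqref{period} and \eqref{curve} for the point $0$. The lines spanned by $m^c$ and $Am^c$ form a fixed nonzero angle, so one of them forms at least half that angle with the line spanned by $n^c$. Call the corresponding pair $(\gamma',m)$. Then $\ell(s,t)=sn^c-tm^c$ satisfies $\|\ell^{-1}\|\le C\va^{-N^2}$. Consider
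\[
\Psi(s,t)=\big([\gamma(s),\gamma'(t)]-\gamma'(t)\big)^c,\qquad |(s,t)|\le\va^{-2N^2}.
\]
On this disc $|\gamma(s)|,|\gamma'(t)|\le C\va^{-2N^2-N}=o(L)$. Lemma \ref{holonomy} and \eqref{curve} give
\[
|\Psi-\ell|\le C\log L+C\va^{-N}\le C\va^{-N}.
\]
Since $N^2+N<2N^2$, Lemma \ref{brouwer} provides a zero $(s,t)$ of $\Psi$. Center leaves are graphs, so this means that $[\gamma(s),\gamma'(t)]=\gamma'(t)$. In other words, two legs join $\gamma(s)$ to $\gamma'(t)$.

\emph{Removing the jumps.} By \eqref{curve} we can now go from $x+\lfloor s\rfloor n$ to $\lfloor t\rfloor m$ in six steps: a leg, a jump to $\gamma(s)$, two legs to $\gamma'(t)$, a jump and a leg. The jumps have size at most $C\va$, and the legs have size $o(L)$. Translating, we get such a sequence from $x$ to $k=\lfloor t\rfloor m-\lfloor s\rfloor n$. Apply Lemma \ref{jumps} in both directions. The error $CL^{6\beta-1/(3N^2)}$ is less than $L^{-a}$ for large $L$.
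\end{proof}

\section{Proof of Stable Ergodicity}\label{ergodicity}

By Theorem \ref{BW} it suffices to prove essential accessibility. Let $P=W^c(0)$, identified with $E^c$, and define $\pi:\R^N\to P$ by $\pi(x)=[x,0]$.

\subsection{The Accessible Case}

\begin{lemma}\label{open}
If $AC(0)\cap P\ne\{0\}$, then $f$ is accessible.
\end{lemma}

\begin{proof}
By Theorem \ref{density}, it is enough to show that $AC(0)$ contains a neighborhood of $0$ in $P$.

Take an $su$-path $\gamma:[0,1]\to\R^N$ from $0$ to another point of $P$. Let $g_t:P\to P$ be the composition of the holonomies along the legs of $\gamma|_{[0,t]}$, followed by $h_{\gamma(t)0}$. These diffeomorphisms keep each point in its class and vary continuously in $C^1_{\mathrm{loc}}$, with $g_0=\mathrm{id}$ and $g_1(0)\neq0$. Let $t_0$ be the last time at which $g_t(0)=0$, and replace $g_t$ by $g_{t_0+t}\circ g_{t_0}^{-1}$. We then have in addition $g_t(0)\ne0$ for $t>0$.

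For small $r>0$, let $\tau$ be the first time at which $v=g_\tau(0)$ has norm $r$. Then $\tau\to0$ as $r\to0$. Hence, uniformly for $0\le t\le\tau$ and $z=O(r)$,
\[
g_t(z)=z+g_t(0)+o(r),\qquad g_\tau^{-1}(z)=z-v+o(r).
\]
Put $\Gamma_s=g_{(s-\lfloor s\rfloor)\tau}\circ g_\tau^{\lfloor s\rfloor}$, which is continuous in $s\in\R$. For bounded $s$ and $z=O(r)$ we get $|\Gamma_s(z)-z-sv|\le3r$ once $r$ is small.

As $B$ has no real eigenvalue, $|sv+tBv|\ge cr|(s,t)|$, with $c>0$ independent of $r$. On the disc $|(s,t)|\le11/c$ consider
\[
\Psi(s,t)=\Gamma_s\big(F(\Gamma_t(0))\big)\in AC(0)\cap P .
\]
Since $\|B\|\le2$, we have $|\Psi(s,t)-sv-tBv|\le10r$ for small $r$. Lemma \ref{brouwer}, applied to $\Psi-w$, shows that $\Psi$ takes every value $w$ with $|w|\le r$.
\end{proof}

\subsection{The Integrable Case}\label{averaging}

Assume from now on that $AC(0)\cap P=\{0\}$.

\begin{lemma}\label{submersion}
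The map $\pi$ is a $C^1$ submersion whose fibers are the accessibility classes.
\end{lemma}

\begin{proof}
For $k\in\Z^N$, the class $AC(k)$ meets $W^c(k)$ only at $k$. Using the bijections $h_{ky}$, we see that it meets each center leaf exactly once. By Theorem \ref{density}, the union of these classes meets each center leaf in a dense subset. Let $y$ lie in $W^s(x)$ or $W^u(x)$. Then $\pi\circ h_{xy}=\pi$ on that dense subset of $W^c(x)$, hence also at $x$. So $\pi(y)=\pi(x)$, and $\pi$ is constant on classes. As $\pi(x)\in AC(x)$, the fibers are exactly the classes.

Let $\Pi_x$ be the projection onto $E^c_f(x)$ along $E^s_f(x)\oplus E^u_f(x)$. For $y$ near $x$, the definition of $[y,x]$ writes $y-x$ as the sum of an unstable, a stable and a center chord, each of length $O(|y-x|)$. The bundles are continuous, so $[y,x]-x=\Pi_x(y-x)+o(|y-x|)$. Since $\pi(y)=h_{x0}([y,x])$, the map $\pi$ is differentiable at $x$, with derivative $w\mapsto Dh_{x0}(x^c)(\Pi_xw)^c$. This is onto, and continuous in $x$ by Lemma \ref{holonomy}.
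\end{proof}

For $n\in\Z^N$ define $T_n:P\to P$ by $T_n(z)=\pi(z+n)$, and let $z_n=\pi(n)$. By Lemma \ref{submersion},
\begin{equation}\label{action}
\pi(x+n)=T_n(\pi(x)),\qquad\text{and in particular}\qquad T_n(z_k)=z_{n+k}.
\end{equation}
In coordinates, $T_n$ is the translation by $n^c$ followed by $h_{n0}$. Lemma \ref{holonomy} therefore gives
\begin{equation}\label{growth}
|z_n-n^c|\le C\log(2+|n|),\qquad\|T_n\|_*\le C(2+|n|)^\beta .
\end{equation}
By Theorem \ref{density}, the points $z_k$ are dense in $P$, and every orbit $\{T_n(z)\}_n$ comes arbitrarily close to $0$.

\begin{lemma}\label{linearization}
There is a $C^1$ diffeomorphism $\Theta:P\to E^c$ such that $\Theta(z_n)=n^c$ and $\Theta\circ T_n=\Theta+n^c$ for all $n\in\Z^N$.
\end{lemma}

\begin{proof}
For $L$ a power of $2$, set
\[
\Theta_L(z)=\frac1{L^N}\sum_{n\in\{1,\dots,L\}^N}\big(T_n(z)-z_n\big).
\]
By \eqref{growth}, $\|\Theta_L\|_*\le CL^\beta$. Write $d_n=z_n-n^c$. By \eqref{action}, $\Theta_L(z_k)-k^c$ is the average of $d_{n+k}-d_n$, in which all but $C|k|L^{N-1}$ terms cancel. Hence
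\begin{equation}\label{onorbit}
|\Theta_L(z_k)-k^c|\le CL^{-1/2}\log L\qquad\text{for }|k|\le2\sqrt L .
\end{equation}
Fix a disc in $P$ and let $L$ be large. By Theorem \ref{density}, applied with $\sqrt L$, each point of the disc is within $L^{-a/2}$ of some $z_k$ with $|k|\le2\sqrt L$. So \eqref{onorbit} and the Lipschitz bound give $|\Theta_{2L}-\Theta_L|\le CL^{\beta-a/2}$ on the disc. Now use \eqref{interp} with $\alpha=\frac12$ and $t=L^{-a/3}$. On a slightly smaller disc,
\[
\|D\Theta_{2L}-D\Theta_L\|\le CL^{\beta-a/6}.
\]
Since $\beta<a/6$, the maps $\Theta_L$ converge in $C^1_{\mathrm{loc}}$ to a map $\Theta$. By \eqref{onorbit}, $\Theta(z_k)=k^c$. The identity $\Theta\circ T_n=\Theta+n^c$ thus holds at every $z_k$, hence everywhere.

It remains to see that $\Theta$ is a diffeomorphism. By \eqref{action}, the continuous map $x\mapsto\Theta(\pi(x))-x^c$ is $\Z^N$-periodic. So $\Theta-\mathrm{id}$ is bounded, and $\Theta$ is proper and, by Lemma \ref{brouwer}, onto. By Sard's theorem the open set $\Omega=\{\det D\Theta\ne0\}$ is nonempty. By the chain rule, $z\in\Omega$ if and only if $T_n(z)\in\Omega$. Now $\Omega$ contains some $z_k=T_k(0)$, so it contains $0$. It therefore meets every orbit, and $\Omega=P$. A proper local diffeomorphism of the plane is a covering, hence a diffeomorphism.
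\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{open} we may assume $AC(0)\cap P=\{0\}$. Then $H=\Theta\circ\pi$ is a $C^1$ submersion of $\R^N$ onto $E^c$, its fibers are the classes, and $H(x+n)=H(x)+n^c$. A measurable union of classes in $\T^N$ lifts to a set $H^{-1}(X)$, where $X\subset E^c$ is invariant under the translations by $n^c$, $n\in\Z^N$. These vectors are dense, since $n^c=\Theta(z_n)$. Locally $H$ is a projection in $C^1$ coordinates, so $X$ is Lebesgue measurable by Fubini's theorem. Being invariant under a dense group of translations, $X$ is null or conull, and then so is $H^{-1}(X)$. Thus $f$ is essentially accessible, and Theorem \ref{BW} applies.
\end{proof}

\chapter{Delocalization for Schr\"odinger Operators on Large Graphs}\label{ch:graphs}

\section{Introduction}

\subsection{Context}

Let $\mathcal F$ be a family of finite graphs with degrees at most $d$, and fix $\lambda>0$. For a graph in $\mathcal F$ with $n$ vertices, a \emph{potential} is a function $V$ from the vertices to $[-\lambda,\lambda]$. The operator $H_V=\Delta+V$, where $\Delta$ is the graph Laplacian, has eigenvalues $E_1\le\dots\le E_n$ in $[-R,R]$, with $R=\lambda+2d+1$. Let $\sigma_{V,v}$ be its spectral measure at the vertex $v$. The density of states is
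\[
\tilde\sigma_V=\frac1n\sum_v\sigma_{V,v}=\frac1n\sum_i\delta_{E_i},
\]
and its distribution function is the IDS. If $\sigma_{V,v}$ has no atom of weight greater than $\va$, then $|\psi(v)|^2\le\va$ for every unit eigenvector $\psi$.

Avila and Damanik \cite{AD} showed that in a large box of a Euclidean lattice, this can be achieved at most vertices by a small change of any potential. (We rely on \cite{U} for the description of their work.) Avila and Ulliana \cite[Chapter 3]{U} extended the result to families with \emph{asymptotically $\omega$-uniformly continuous IDSs}. This means that the sup distance from the IDS to the functions with modulus of continuity $\omega$ tends to $0$ as $n\to\infty$, uniformly in the graph and the potential. It immediately gives the following property.
\begin{itemize}
\item[$(*)$] For each $\theta>0$ there are $\eta>0$ and $n_0$ such that $\tilde\sigma_V([E-\eta,E+\eta])\le\theta$ for every graph in $\mathcal F$ with $n\ge n_0$, every potential $V$ and every $E$.
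\end{itemize}

\subsection{Main Result}

\begin{theorem}[Avila--Ulliana]\label{main2}
Suppose that $\mathcal F$ satisfies $(*)$, and let $\va,\delta>0$. For every sufficiently large graph in $\mathcal F$ and every potential $V$ on it, there is a potential $W$ with $\|W-V\|_\infty<\delta$ such that, for all but at most $\delta n$ vertices $v$, the measure $\sigma_{W,v}$ has no atom of weight greater than $\va$.
\end{theorem}

This is the asymptotically dense delocalization of \cite{U}. For boxes, \cite{U} also records an explicit size threshold; we do not track one.

\section{Plan of Proof}

The proof in \cite{U} treats one short spectral interval at a time. It needs a double induction, and estimates that protect each interval from the later perturbations. We keep its basic idea, which comes from \cite{AD}: a sum over the eigenvalues with rapidly alternating signs is small, so its gradient is small somewhere. But we follow a single number. Define the probability measure and the kernels
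\[
M_V=\frac1n\sum_v\sigma_{V,v}\otimes\sigma_{V,v},\qquad K_\eta(x,y)=\max\Big(0,1-\frac{|x-y|}\eta\Big),
\]
and put
\[
Q_\eta(V)=\int K_\eta\,dM_V\in[0,1],\qquad Q_0(V)=M_V(\{x=y\})=\frac1n\sum_v\sum_E\sigma_{V,v}(\{E\})^2 .
\]
It suffices to find $W$ near $V$ with $Q_0(W)<\va^2\delta$. For a continuous cutoff $\chi:[-R,R]\to[0,1]$, let
\[
S_{\eta,\chi}(V)=\int\chi(x)\chi(y)\Big(K_\eta(x,y)-\frac12\Big)\,dM_V(x,y).
\]
If $Q_0(V)$ is not small, a sparse random cutoff makes $S_{\eta,\chi}$ positive by a definite amount. A small perturbation keeps this so, while making $S_{\eta',\chi}$ almost nonpositive at a finer scale $\eta'$. The difference between the two is a lower bound for $Q_\eta-Q_{\eta'}$, so the step can be repeated only boundedly often.

\section{Real Analysis Preliminaries}

\begin{lemma}\label{continuity}
For each continuous $\phi$ on $[-R,R]^2$ and each $\theta>0$ there is $r>0$, independent of the graph, such that $|\int\phi\,dM_V-\int\phi\,dM_W|\le\theta$ whenever $\|V-W\|_\infty\le r$.
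\end{lemma}

\begin{proof}
By Weierstrass' theorem it suffices to treat $\phi=x^iy^j$. In that case the integral is $\frac1n\sum_v(H_V^i)_{vv}(H_V^j)_{vv}$, and $\|H_V^i-H_W^i\|\le iR^{i-1}\|V-W\|_\infty$.
\end{proof}

Consider the functions that take the values $0$ or $1$ on $\frac\eta4\Z$ and are affine between consecutive nodes. Their restrictions to $[-R,R]$ form a finite set $X_\eta$.

\begin{lemma}\label{cutoff}
If $Q_0(V)\ge q>0$, then for each $\eta>0$ some $\chi\in X_\eta$ satisfies $S_{\eta,\chi}(V)\ge q^2/32$.
\end{lemma}

\begin{proof}
Give each node the value $1$ with probability $p=q/4$, independently. Then $\mathbb E\chi(x)=p$ and $\mathbb E\chi(x)^2\ge p/2$. The expectation of the integrand of $S_{\eta,\chi}$ is thus at least $p/4$ for $x=y$. It is nonnegative for $|x-y|\le\eta/2$, where $K_\eta\ge\frac12$. Elsewhere $\chi(x)$ and $\chi(y)$ are independent, so it is at least $-p^2/2$. Hence $\mathbb ES_{\eta,\chi}(V)\ge pq/4-p^2/2=q^2/32$.
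\end{proof}

\section{Perturbations Producing Delocalization}

\begin{lemma}\label{perturbation}
Assume $(*)$, and let $r,\theta>0$. For all sufficiently small $\eta'>0$ and all sufficiently large graphs in $\mathcal F$ the following holds. If $\|V\|_\infty\le\lambda-r$ and $\chi:[-R,R]\to[0,1]$ is continuous, there is $W$ with $\|W-V\|_\infty\le r$ and $S_{\eta',\chi}(W)\le3\theta$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge8R/(\theta^2r)$. Take $\eta'$ small and $n\ge m$ large, so that $(*)$ holds at scale $\eta'$ with $\theta/m$ in place of $\theta$. Let $k=\lceil n/m\rceil\le2n/m$ and $b_i=(-1)^{\lfloor i/k\rfloor}$, and define
\[
\Phi(W)=\sum_{i=1}^nb_i\int_{-R}^{E_i(W)}\chi(x)\,dx=\int_{-R}^R\chi(x)\sum_{i:\,E_i(W)>x}b_i\,dx .
\]
A sum of consecutive $b_i$ has modulus at most $k$, so $|\Phi|\le2Rk$. Let $W$ maximize
\[
\Phi(W)-\theta\sum_v|W(v)-V(v)|
\]
on the cube $\|W-V\|_\infty\le r$. Comparing with $V$ gives $\theta\sum_v|W(v)-V(v)|\le4Rk$. So at most $4Rk/(\theta r)\le\theta n$ vertices have $|W(v)-V(v)|=r$. Call the other vertices \emph{free}. From here on $E_i$ and $\sigma_v$ refer to $W$.

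Let $Z$ be the set of points at distance at most $\eta'$ from one of $E_k,E_{2k},\dots$. There are at most $m$ of these, so $\tilde\sigma_W(Z)\le\theta$. For each eigenvalue $x$, choose $i$ with $E_i=x$ and put $b(x)=b_i$. The signs change only at multiples of $k$. Hence, for an eigenvalue $x$,
\begin{equation}\label{signs}
x\notin Z\ \text{ and }\ |E_j-x|\le\eta'\quad\Longrightarrow\quad b_j=b(x).
\end{equation}

Let $v$ be free. By Rellich's theorem and the Hellmann--Feynman formula \cite[Chapter II, \S6]{K}, the right derivatives of the $E_i$ with respect to $W(v)$ exist and equal $|\psi_i(v)|^2$, for some orthonormal basis with $H_W\psi_i=E_i\psi_i$. The same holds for the left derivatives. So each one-sided derivative of $\Phi$ has the form $\sum_ib_i\chi(E_i)|\psi_i(v)|^2$, and by \eqref{signs} it is within $2\sigma_v(Z)$ of $\int b\chi\,d\sigma_v$. By maximality, the right derivative is at most $\theta$ and the left one is at least $-\theta$. Thus
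\[
\Big|\int b\chi\,d\sigma_v\Big|\le\theta+2\sigma_v(Z).
\]
This integral has modulus at most $1$ at every vertex. Averaging over all vertices, we find
\begin{equation}\label{gradient}
\int\chi(x)\chi(y)\,b(x)b(y)\,dM_W=\frac1n\sum_v\Big(\int b\chi\,d\sigma_v\Big)^2\le4\theta .
\end{equation}
Finally, any two eigenvalues $x,y$ satisfy
\[
2K_{\eta'}(x,y)-1\le b(x)b(y)+2\cdot\mathbf 1_Z(x).
\]
Indeed, the left side is $-1$ if $|x-y|>\eta'$, and otherwise the right side is at least $1$ by \eqref{signs}. Multiply by $\chi(x)\chi(y)$ and integrate. By \eqref{gradient}, $2S_{\eta',\chi}(W)\le4\theta+2\theta$.
\end{proof}

\section{The Iterative Scheme}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume $\delta<\lambda$. Put $q=\va^2\delta$ and $\theta=q^2/192$, and fix an integer $J>1/\theta$.

We first choose the scales, starting from $\eta_0=1$. Given $\eta_j$, Lemma \ref{continuity} provides $r_j\in(0,\delta/(3J)]$ such that a perturbation of size at most $r_j$ changes $Q_{\eta_j}$, and each $S_{\eta_j,\chi}$ with $\chi\in X_{\eta_j}$, by at most $\theta$. Lemma \ref{perturbation}, applied to $r_j$ and $\theta$, then provides $\eta_{j+1}\le\eta_j$ and a lower bound on $n$. None of these choices depends on the graph or on $V$. Let $n$ exceed the bounds for $j=0,\dots,J-1$.

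Choose $V_0$ with $\|V_0-V\|_\infty\le\delta/3$ and $\|V_0\|_\infty\le\lambda-\delta/3$. Suppose that $j<J$, that $\|V_j-V_0\|_\infty\le j\delta/(3J)$, and that $Q_0(V_j)\ge q$. Lemma \ref{cutoff} gives $\chi\in X_{\eta_j}$ with $S_{\eta_j,\chi}(V_j)\ge6\theta$. Lemma \ref{perturbation} gives $V_{j+1}$, within $r_j$ of $V_j$, with $S_{\eta_{j+1},\chi}(V_{j+1})\le3\theta$. Since $K_{\eta_j}\ge K_{\eta_{j+1}}$ and $0\le\chi\le1$,
\[
Q_{\eta_j}(V_{j+1})-Q_{\eta_{j+1}}(V_{j+1})\ge S_{\eta_j,\chi}(V_{j+1})-S_{\eta_{j+1},\chi}(V_{j+1})\ge5\theta-3\theta .
\]
Also $Q_{\eta_j}(V_{j+1})\le Q_{\eta_j}(V_j)+\theta$. Therefore
\[
Q_{\eta_{j+1}}(V_{j+1})\le Q_{\eta_j}(V_j)-\theta .
\]
These numbers lie in $[0,1]$, so this cannot happen $J$ times. Hence some $W=V_j$ has $Q_0(W)<\va^2\delta$, and $\|W-V\|_\infty\le2\delta/3$. Each vertex with an atom of weight greater than $\va$ contributes more than $\va^2/n$ to $Q_0(W)$, so there are fewer than $\delta n$ of them.
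\end{proof}

\section{Regularity of the IDS}

For boxes, $(*)$ is known from \cite{CS,BK}. In \cite{U} it is extended to truncated propagating graphs by means of a Thouless formula. These examples can also be checked with a finite determinant, in the spirit of \cite{CS} and \cite{L}.

\begin{lemma}
Suppose that a graph has vertices $v_1,\dots,v_m$ and $w_1,\dots,w_m$ such that $w_i$ is adjacent to $v_i$, while for $j>i$ the vertex $w_j$ is neither adjacent nor equal to $v_i$. Then, for every potential $V$, every $E\in[-R,R]$ and $0<\eta<1$,
\[
\tilde\sigma_V([E-\eta,E+\eta])\le\frac{n-m}n+\frac{\log(2R)}{\log(1/\eta)} .
\]
\end{lemma}

\begin{proof}
The submatrix of $H_V-E$ with rows $v_i$ and columns $w_j$ is triangular with unit diagonal. So the product of the $m$ largest singular values $|E_i-E|$ of $H_V-E$ is at least $1$. If $l>n-m$ eigenvalues lie within $\eta$ of $E$, this yields $1\le(2R)^n\eta^{\,l-(n-m)}$.
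\end{proof}

In a box of side $N$, list the vertices $v$ for which $v+e_1$ is in the box by increasing first coordinate, and take $w_i=v_i+e_1$. Then $(n-m)/n=1/N$. In a truncated propagating graph in the sense of \cite{U}, use its order and its shift in the same way. Then $(n-m)/n$ is at most the inverse of the length. So both families satisfy $(*)$ as the side or the length grows, and Theorem \ref{main2} applies to them.

\end{document}
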